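\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[The fractional De Giorgi conjecture]{A counterexample to the fractional De Giorgi conjecture in dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fractional Allen--Cahn equation, De Giorgi conjecture, small order limit, logarithmic $1$-Laplacian, Lawson cone, Hardy inequality.}
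\subjclass[2020]{Primary: 35R11; 35B08; 35J61, Secondary: 49Q05; 35A23.}

\begin{document}

\begin{abstract}
We show that the De Giorgi conjecture for $(-\Delta)^su=u-u^3$ is false in $\R^8$ for all sufficiently small $s>0$. The counterexample is strictly monotone in one direction and minimizes the energy. We also obtain an entire minimizer in $\R^7$ which is not one-dimensional.

The construction starts from the expansion of the fractional $1$-Laplacian at $s=0$. On quadratic forms, the logarithmic term of this expansion is explicit. This leads to a Hardy-type inequality for a Lawson cone in $\R^7$, which we transfer to the Allen--Cahn energy by a convexity argument for level sets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
De Giorgi conjectured that a bounded entire solution of $-\Delta u=u-u^3$ which increases in one direction is one-dimensional, that is, a function of $e\cdot x$ for some $e$, provided that $N\leq8$. Savin \cite{S09} proved this for solutions with limits $\pm1$, and del Pino, Kowalczyk, and Wei \cite{PKW11} gave counterexamples for $N\geq 9$. A proof of the full statement in dimension eight appears in the recent preprint \cite{O26}. The \textit{fractional De Giorgi conjecture} is the same assertion, for $N\leq 8$ and $s\in(0,1)$, for the equation
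\begin{equation}\label{AC}
(-\Delta)^su=u-u^3,\qquad\text{where}\quad(-\Delta)^su(x)=C_{N,s}\,p.v.\int_{\R^N}\frac{u(x)-u(y)}{|x-y|^{N+2s}}\,dy
\end{equation}
has the Fourier symbol $|\cdot|^{2s}$.

The conjecture is true for $N=2$ \cite{CS15,SV09}, for $N=3$ \cite{CC14,DFV18}, and for $N=4$, $s=\frac12$ \cite{FS20}. For solutions with limits $\pm1$, it holds up to $N=8$ if $s>\frac12$ \cite{S18} or if $s$ is slightly below $\frac12$ \cite{DSV20}. For $s<\frac12$, Cabr\'e, Cinti, and Serra \cite{CCS21} reduced it to the flatness of stable cones for the fractional perimeter, a question with much recent progress \cite{T26,DSTV26}. Counterexamples for $N\geq9$ and $s>\frac12$ were announced in \cite{CLW17}. To our knowledge, no counterexample with $N\leq8$ was known for any $s$.

There is geometric evidence that small orders are exceptional. D\'avila, del Pino, and Wei \cite{DPW18} found, by evaluating integrals numerically, that nonlocal Lawson cones in $\R^7$ are stable when the order is close to zero. Very recently, Palatucci \cite{P26} obtained a minimizing Lawson cone in $\R^7$; see \cite{PW26} for the Simons cone and for entire minimal graphs in $\R^9$. A minimizing cone does not by itself produce a solution of \eqref{AC}, because rescaled minimizers might converge to the cone while their interfaces stay far from its vertex. Excluding this is one of our main tasks.

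Our approach comes from the work of Dyda, Jarohs, and Sk \cite{DJS24}. Extending \cite{CW19}, they differentiate the nonlinear operator $(-\Delta_p)^s$, $p>1$, at $s=0$ and use the resulting logarithmic $p$-Laplacian to describe problems of small order. We carry out this expansion for $p=1$ and for quadratic forms; a related expansion of the perimeter is studied in \cite{LNP21}. The leading term fixes the aperture of the cone, and the logarithmic term decides whether it is minimizing.

\subsection{Main results}
Minimizers of the energy associated with \eqref{AC} are defined in Section \ref{prelim}. Our main result disproves the conjecture.

\begin{thm}\label{main}
There is $s_0>0$ such that, for every $s\in(0,s_0)$, equation \eqref{AC} has a smooth solution $u:\R^8\to(-1,1)$ with $\partial_{x_8}u>0$ which is not one-dimensional. Moreover, $u$ is a minimizer in $\R^8$.
\end{thm}

To describe the underlying geometry, let $G=O(4)\times O(3)$ act on $\R^7=\R^4\times\R^3$, and for $\beta\in(0,1)$ put
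$$
t(x)=\frac{x_1^2+\dots+x_4^2}{|x|^2},\qquad Q_\beta(x)=|x|^2(t(x)-\beta),\qquad \cC_\beta=\{Q_\beta>0\}.
$$
Let $\beta_0$ be the value for which $\cC_{\beta_0}$ covers half of the unit sphere. Section \ref{expansion} provides numbers $\beta_s\to\beta_0$, and we write $Q=Q_{\beta_s}$ and $\cC=\cC_{\beta_s}$. Minimizers of the classical energy are one-dimensional for $N\leq7$ \cite{S09}. The next theorem shows that this fails for small $s$.

\begin{thm}\label{seven}
For $s\in(0,s_0)$ there is a $G$-invariant minimizer $v:\R^7\to(-1,1)$ such that $v(r\,\cdot)\to\sgn Q$ in $L^1_{loc}(\R^7)$ as $r\to\infty$. In particular, $v$ is not one-dimensional.
\end{thm}

Both theorems rest on the following inequality for the fractional perimeter $P$ of order $2s$.

\begin{thm}[Hardy-type inequality]\label{hardy}
There is $c_0>0$ such that, for all $s\in(0,s_0)$, $R>0$, and all measurable $E\subset\R^7$ with $E\triangle\cC\subset B_R$,
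\begin{equation}\label{eq:hardy}
P(E,B_R)-P(\cC,B_R)\geq c_0\int_{E\triangle\cC}\frac{|Q(x)|}{|x|^{2+2s}}\,dx .
\end{equation}
\end{thm}

For $E\subset\cC$, this is a boundary Hardy inequality with $p=1$ for the function $1_{\cC\setminus E}$, with constant one in front of the killing measure of $\cC$ and with a remainder. For the classical perimeter, estimates of this kind are due to De Philippis and Maggi \cite{DM14}. The existence of a minimizing cone in $\R^7$ should be credited to \cite{P26}. We need the remainder, with $c_0$ independent of $s$, and give an independent proof. Its only numerical input is a few constants and a table with ten entries.

\begin{remark}
We do not estimate $s_0$. As in De Giorgi's original formulation, Theorem \ref{main} makes no assertion about the limits as $x_8\to\pm\infty$. By \cite{CCS21}, a counterexample in a lower dimension with $s<\frac12$ would require a nonflat stable cone in dimension at most six.
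\end{remark}

\subsection{Plan of the paper}
Section \ref{preliminaries} contains known facts and kernel estimates. The expansion at $s=0$ is derived in Section \ref{expansion}, and Theorem \ref{hardy} is proved in Section \ref{sec:hardy}. In Section \ref{sets} we determine how invariant minimizing sets approach $\cC$, in the spirit of Hardt and Simon \cite{HS85}. Section \ref{dirichlet} treats the Dirichlet problem in large balls and ends with the proof of Theorem \ref{seven}, whose classical analogue in $\R^8$ is due to Liu, Wang, and Wei \cite{LWW17}. In Section \ref{eight} we deduce Theorem \ref{main} by adapting the argument of Jerison and Monneau \cite{JM04}.

\section{Preliminaries and known results}\label{preliminaries}
\subsection{Notation}
Throughout, $0<s\leq\frac18$, $K(z)=|z|^{-N-2s}$, and $\gamma=\frac72-s$. Except in Sections \ref{prelim} and \ref{eight}, we have $N=7$. We let $\omega_7$ be the area of $S^6$. Sets are identified up to null sets, and $\partial E$ is the measure-theoretic boundary. Under the normalized measure on $S^6$, the variable $t$ has the density $\varrho(t)=\frac{15}4t\sqrt{1-t}$. We use the coordinates
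$$
r=|x|,\qquad \ell=\ln r,\qquad m=\int_t^1\varrho=(1-t)^{3/2}\Big(1+\frac32t\Big).
$$
In double integrals, a prime refers to the second point, and $\tau=\ell'-\ell$. Since $m>\frac12$ at $t=0.586$ and $m<\frac12$ at $t=0.587$, we have $0.586<\beta_0<0.587$. A function, or the indicator of a set, is called \textit{admissible} if on each sphere $\partial B_r$ it is a nonincreasing function of $m$.

\subsection{Minimizers}\label{prelim}
Let $\Omega$ be a bounded convex open set, $W(u)=\frac14(1-u^2)^2$, and
$$
\cE(u,\Omega)=\frac{C_{N,s}}4\iint_{\R^{2N}\setminus(\Omega^c)^2}|u(x)-u(y)|^2K(x-y)\,dxdy+\int_\Omega W(u)\,dx .
$$
Let $P(E,\Omega)$ be the integral of $K(x-y)$ over $(E\times E^c)\setminus(\Omega^c)^2$. A function $u:\R^N\to[-1,1]$ is a \textit{minimizer in $\Omega$} if it minimizes $\cE(\cdot,\Omega)$ among the functions with the same values in $\Omega^c$. In an unbounded convex set, we require this in all bounded convex open subsets. Minimizing sets for $P$ are defined likewise. We use the following known facts.
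\begin{enumerate}
\item[(F1)] Since $\iint_{\Omega\times\Omega^c}K<\infty$, minimizers exist for all exterior data, and a.e.\ limits of minimizers are minimizers. They solve \eqref{AC} in $\Omega$ and satisfy uniform interior $C^2$ estimates. Two ordered solutions which touch in $\Omega$ coincide in $\R^N$.
\item[(F2)] \cite{CS15,PSV13} Up to translation, \eqref{AC} has a unique increasing solution $\Phi$ on $\R$ with limits $\pm1$. It satisfies $\Phi'>0$, and $\Phi(x_N)$ is a minimizer in $\R^N$.
\item[(F3)] \cite{SV12} Let $u_n$ be minimizers in $B_{R_n}$ and $r_n\to\infty$. If $R_n/r_n\to\infty$, a subsequence of $u_n(r_n\cdot)$ converges in $L^1_{loc}$ to $1_E-1_{E^c}$, where $E$ is minimizing in $\R^N$. If $r_n=R_n$ and the rescaled exterior data converge a.e.\ to a function with values $\pm1$, the same holds with $E$ minimizing in $B_1$.
\item[(F4)] \cite{CRS10} Let $E$ be minimizing in $\R^N$ with $\partial E\neq\emptyset$. Its blow-downs, and its blow-ups at boundary points, are minimizing cones with nonempty boundary. The convergence is in $C^1$ near smooth points of the limit. By the monotonicity formula, if $0\in\partial E$ and some blow-up at $0$ equals some blow-down, then $E$ is that cone.
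\end{enumerate}

Let $w=v-u$ and let $A$ be a set such that $w1_A$ has finite energy and vanishes outside $\Omega$. Expanding the squares gives
\begin{equation}\label{exchange}
\cE(u+w1_A,\Omega)+\cE(v-w1_A,\Omega)-\cE(u,\Omega)-\cE(v,\Omega)=C_{N,s}\iint_{A\times A^c}w(x)w(y)K(x-y)\,dxdy .
\end{equation}
For indicator functions, the same holds for $P$ with the constant $2$. The left-hand side is nonnegative if $u$ and $v$ are minimizers. The choice $A=\{w<0\}$ then yields the following.

\begin{lemma}\label{compare}
Let $u,v$ be minimizers, or indicators of minimizing sets, in $\Omega$, with $u\leq v$ in $\Omega^c$. Then $u\leq v$ or $v\leq u$ in $\R^N$. In particular, $u\leq v$ if the exterior data differ.
\end{lemma}

\subsection{Averages over orbits}
Let $U,V$ be independent random variables on $[-1,1]$ with densities $\frac2\pi\sqrt{1-y^2}$ and $\frac12$. If one of two unit vectors with parameters $t,t'$ is averaged over its $G$-orbit, their scalar product is distributed as
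$$
Z=Z_{t,t'}=\sqrt{tt'}\,U+\sqrt{(1-t)(1-t')}\,V .
$$
With $J(t)=\varrho(t)\sqrt{t(1-t)}$, we have for continuous $f$
\begin{equation}\label{rotation}
\frac{\partial}{\partial t}\int_{t'}^1\EE f(Z_{t,y})\varrho(y)\,dy=\frac{J(t')}{\sqrt{t(1-t)}}\,\EE\big[UVf(Z_{t,t'})\big].
\end{equation}
Indeed, write the left integral as $\fint_{S^6}1_{\{t(\theta)>t'\}}f(e\cdot\theta)\,d\theta$ with $e=\sqrt t\,e_1+\sqrt{1-t}\,e_5$. Then transfer the rotation of $e$ to $\theta$, and use $(\theta_1\partial_5-\theta_5\partial_1)t(\theta)=-2\theta_1\theta_5$. Since $U$ has a bounded density, \eqref{rotation} extends to $f=\ln|\cdot|$ by approximation.

For $\tau\neq0$, we define as functions of $(m,m')$
$$
k=\EE(2\cosh\tau-2Z)^{-\frac72-s},\qquad \tilde k=\EE\big[UV(2\cosh\tau-2Z)^{-\frac72-s}\big],\qquad \Gamma=\int_0^m\int_0^{m'}k .
$$
On $G$-invariant functions, $K(x-y)\,dxdy$ becomes $\omega_7^2(rr')^\gamma k\,dm\,dm'd\ell\,d\ell'$. The number $\bar k=\int_0^1k\,dm'$ depends only on $\tau$. By \eqref{rotation}, $-\partial_m^2\Gamma=\frac{J'}J\tilde k$, where $J'=J(t')$. Thus the negative Hessian of $\Gamma$, applied to the vectors $(\phi,\phi')$ and $(\psi,\psi')$, is
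\begin{equation}\label{hessian}
\begin{split}
\cQ(\phi,\psi)&=\tilde k\Big(\frac{J'}J\phi\psi+\frac J{J'}\phi'\psi'\Big)-k(\phi\psi'+\phi'\psi)\\
&=\tilde kJJ'\Big(\frac\phi J-\frac{\phi'}{J'}\Big)\Big(\frac\psi J-\frac{\psi'}{J'}\Big)-(k-\tilde k)(\phi\psi'+\phi'\psi).
\end{split}
\end{equation}

\begin{lemma}\label{kernel}
We have $0\leq\tilde k<k$, and $k\leq Ce^{-(\gamma+2s)|\tau|}$ for $|\tau|\geq1$. If $|\tau|\leq1$, $m\in[\frac14,\frac34]$, and $d=|\tau|+|m-m'|$, then
$$
C^{-1}d^{-2-2s}\leq k\leq Cd^{-2-2s}\qquad\text{and}\qquad k-\tilde k\leq C_sd^{-2s}.
$$
Only the last constant depends on $s$.
\end{lemma}
\begin{proof}
Expanding in powers of $Z$ shows $\tilde k\geq0$. For $|\tau|\leq1$, the quantity $2\cosh\tau-2Z$ is comparable to $1$ if $|m-m'|\geq\frac18$. Otherwise it is comparable to $d^2+Y$, where $Y=2-U-V$. The density of $Y$ is comparable to $y^{3/2}$ near zero, and $1-UV\leq Y$. The bounds follow by integration.
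\end{proof}

\section{The logarithmic \texorpdfstring{$1$}{1}-Laplacian of a quadratic form}\label{expansion}
Up to a negative factor, the fractional $1$-Laplacian of $Q_\beta$ is
$$
H_{s,\beta}(x)=\frac1{\omega_7}\,p.v.\int_{\R^7}\sgn(Q_\beta(y)-Q_\beta(x))K(x-y)\,dy .
$$
For $\theta\in S^6$ we have $Q_\beta(x+h\theta)-Q_\beta(x)=h(\nabla Q_\beta(x)\cdot\theta+hQ_\beta(\theta))$. The contributions of $h$ and $-h$ cancel if $|hQ_\beta(\theta)|<|\nabla Q_\beta(x)\cdot\theta|$. Otherwise both have the sign of $Q_\beta(\theta)$. Hence the truncated integrals are $O(|x|^{-2s})$ uniformly in the truncation, and
\begin{equation}\label{H}
H_{s,\beta}(x)=|\nabla Q_\beta(x)|^{-2s}F_{s,\beta}(\nu),\qquad F_{s,\beta}(\nu)=\frac1{2s}\fint_{S^6}\sgn Q_\beta(\theta)\,\frac{|Q_\beta(\theta)|^{2s}}{|e_\nu\cdot\theta|^{2s}}\,d\theta .
\end{equation}
Here $\nu=t(\nabla Q_\beta(x))$, and $e_\nu$ is any unit vector with $t(e_\nu)=\nu$. A direct computation gives
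\begin{equation}\label{nu}
\nu-(1-\beta)=\Lambda(t)(t-\beta),\qquad \Lambda(t)=\frac{\beta(1-\beta)}{(1-\beta)^2t+\beta^2(1-t)} .
\end{equation}
The function $\Lambda$ is convex, with $\Lambda(0)=\frac{1-\beta}\beta$, $\Lambda(\beta)=1$, and $\Lambda(1)=\frac\beta{1-\beta}$.

The leading term of $2sF_{s,\beta}$ at $s=0$ is $\fint\sgn Q_\beta$, which vanishes for $\beta=\beta_0$. Up to a constant, the next term is given by the logarithmic operator
$$
F_0(\nu)=-\fint_{S^6}\sgn Q_{\beta_0}(\theta)\,\ln|e_\nu\cdot\theta|\,d\theta .
$$

\begin{lemma}\label{limit}
For small $s$ there is $\beta_s$ with $F_{s,\beta_s}(1-\beta_s)=0$, and $\beta_s\to\beta_0$ as $s\to0^+$. Moreover, $F_{s,\beta_s}\to F_0-F_0(1-\beta_0)$ uniformly on $[0,1]$ and in $C^1_{loc}(0,1)$.
\end{lemma}
\begin{proof}
We have $2sF_{s,\beta}(1-\beta)\to\fint\sgn Q_\beta$ uniformly in $\beta$, and the limit is strictly decreasing. This gives $\beta_s$. Let $L_s(y)=(|y|^{-2s}-1)/(2s)$, which tends to $-\ln|y|$. Up to an additive constant,
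$$
F_{s,\beta}(\nu)=\fint\sgn Q_\beta\,|Q_\beta|^{2s}L_s(e_\nu\cdot\theta)\,d\theta=\int_0^1\sgn(t-\beta)|t-\beta|^{2s}\,T_s(A,B)\varrho(t)\,dt,
$$
where $T_s(A,B)=\EE L_s(AU+BV)$, $A=\sqrt{t\nu}$, and $B=\sqrt{(1-t)(1-\nu)}$. Since $L_s(e\cdot\theta)$ converges in $L^2(S^6)$ uniformly in $e$, the uniform convergence follows. Next,
$$
B\partial_BT_s=\EE L_s(AU+B)-T_s,\qquad (A\partial_A+B\partial_B)T_s=-\EE|AU+BV|^{-2s}.
$$
As $U$ has a bounded density, the right-hand sides converge locally uniformly in $\{A>0\}$ and are bounded by $CA^{-1/2}$. Dominated convergence gives the convergence of the derivatives.
\end{proof}

\begin{lemma}\label{drift}
We have $|F_0'|\leq0.402\,\varrho(\beta_0)$ on $(0,1)$.
\end{lemma}
\begin{proof}
Write $\beta=\beta_0$ and $z^2=w=\frac{(1-\beta)(1-\nu)}{\beta\nu}$. By \eqref{rotation},
$$
F_0'(\nu)=-2\varrho(\beta)(1-\beta+\beta w)\,e(w),\qquad e(w)=z^{-1}\EE\big[UV\ln|U+zV|\big].
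$$
The Stieltjes transform of the semicircle law gives $\EE[U\ln|U+y|]=y-\frac23y^3+\frac23(y^2-1)_+^{3/2}$ for $y\geq0$. Therefore
$$
e(w)=\tfrac13-\tfrac2{15}w+\tfrac2{15}w^{-3/2}(w-1)_+^{5/2}.
$$
For $w\leq1$ and $y=1-w$, we obtain
$$
0\leq(1-\beta+\beta w)e(w)=\tfrac15(1-\beta y)(1+\tfrac23y)\leq\tfrac15\Big(1+\frac{3(\frac23-\beta)^2}{8\beta}\Big)\leq0.201 .
$$
For $w\geq1$, we have $we(w)=\frac14-\frac1{24}w^{-1}-\dots$, where all further coefficients are negative. This function of $w^{-1}$ is concave and decreasing, with value $\frac15$ and slope $-\frac1{15}$ at $1$. With $y=1-w^{-1}$, it follows that $0\leq(1-\beta+\beta w)e(w)\leq\frac15(1-(1-\beta)y)(1+\frac y3)\leq\frac15$.
\end{proof}

By \eqref{H}, \eqref{nu}, and the two lemmas, we have uniformly for $|x|=1$, as $s\to0^+$,
\begin{equation}\label{driftbound}
|H_{s,\beta_s}(x)|\leq(0.402+o(1))\,\varrho(\beta_s)\,\Lambda(t)\,|t-\beta_s| .
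\end{equation}

\section{A Hardy-type inequality for the Lawson cone}\label{sec:hardy}
We use a nonlocal calibration, as in \cite{C20}. The natural candidate $\sgn(Q(y)-Q(x))$ has the divergence $H_{s,\beta_s}$, which has the wrong sign. We correct it on an explicit set of pairs $(x,y)$, using only a lower bound for the kernel of order zero.

Let $\beta\in[0.586,0.587]$. We treat the two sides $\pm(t-\beta)>0$ together and write $t=\beta\pm b_\pm\xi$, where $b_+=1-\beta$, $b_-=\beta$, and $\xi\in(0,1]$. For $q\in(0,1)$, let
$$
A_s(q,t,t')=\EE(1+q-2\sqrt q\,Z)^{-\frac72-s}\geq4^{-s}A_0(q,t,t'),\qquad g(q)=\frac{1-q^{3/4}}{1-q},
$$
and put
$$
\eta_+(z)=(1-z)\Big(1+\frac z2\Big),\qquad\eta_-(z)=(1-z)^2 .
$$
Since $g(q)=\frac34\int_0^1(1-y+yq)^{-1/4}dy$, the function $g$ is convex and decreasing, and $g(q)\leq1-\frac q4$.

\subsection{A lower bound for the kernel of order zero}
\begin{lemma}\label{lower}
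If $t,t'$ lie on the same side and $q^{7/4}\xi<\xi'<q\xi$, then
$$
\varrho(t')A_0(q,t,t')\geq\frac{\varrho(\beta)\,\eta_\pm(q\xi)}{(1-q)^2(1+q)^{3/2}} .
$$
\end{lemma}
\begin{proof}
\textbf{Step 1.} For $A>B\geq0$, Euler's transformation gives
$$
\EE(A-BU)^{-7/2}=A^{-7/2}\,{}_2F_1\big(\tfrac74,\tfrac94;2;\tfrac{B^2}{A^2}\big)=\frac{A^{1/2}}{(A^2-B^2)^2}\,{}_2F_1\big(\tfrac14,-\tfrac14;2;\tfrac{B^2}{A^2}\big).
$$
The last series has negative coefficients after the first one, and its value at $1$ is $\frac{64}{15\pi\sqrt2}>\frac{24}{25}$. Hence the expectation is at least $A(A^2-B^2)^{-2}f(A)$ with $f(A)=A^{-1/2}-\frac{B^2}{25}A^{-5/2}$. Both factors decrease in $A$, and $f$ is convex.

Take $B=2\sqrt{qtt'}$ and $A=1+q-2\sqrt{q(1-t)(1-t')}\,V$. Then $A$ is uniformly distributed on an interval $[A_1,A_2]$ with midpoint $1+q$. By the inequalities of Chebyshev and Jensen,
$$
A_0(q,t,t')\geq\frac{(1+q)f(1+q)}{D}=\frac{\sqrt{1+q}}D\Big(1-\frac{\kappa tt'}{25}\Big),
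$$
where $D=(A_1^2-B^2)(A_2^2-B^2)$ and $\kappa=\frac{4q}{(1+q)^2}\leq1$. With $a=2t-1$ and $a'=2t'-1$, expanding the product gives
$$
D=(1-q^2)^2+4q(qa-a')(a-qa').
$$
\textbf{Step 2.} Let $a_0=2\beta-1\in[0.172,0.174]$, $c=b_\pm\xi$, and $z=q\xi$. Write $\xi'=z(1-(1-q)y)$ with $0<y<g(q)$, and let $L=1+q+q^2y$. Then
$$
\frac D{(1-q^2)^2}=1+\kappa\big(4qc^2yL-a_0^2\mp2a_0c(L-qy)\big),\qquad1\leq L-qy\leq1+q .
$$
From $y\leq1-\frac q4$ we get $yL\leq1+q+\frac q4(1-q)(2q-1)+\frac{q^4}{16}\leq\frac{67}{64}(1+q)$. Moreover, $\frac{tt'}{25}\leq a_0^2+2a_0c$ on the plus side and $\frac{tt'}{25}\leq a_0^2$ on the minus side. Thus the negative terms in $D$ absorb the factor $1-\kappa tt'/25$, at the price of multiplying the positive terms by $\frac{25}{24}$. Using $qc=b_\pm z$ and $q\geq z$, we arrive at
$$
A_0\geq\frac{1}{(1-q)^2(1+q)^{3/2}(1+X_\pm)},\qquad X_+=\frac{3z^2}{1+z},\quad X_-=\frac{0.9z+6.1z^2}{1+z}.
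$$
\textbf{Step 3.} It remains to show that $\eta_\pm(z)(1+X_\pm)\leq\varrho(t')/\varrho(\beta)$. Recall that $\xi'<z$, and that $\varrho$ increases on $[0,\frac23]$ and decreases on $[\frac23,1]$. On the minus side,
$$
\varrho(t')/\varrho(\beta)\geq(1-z)\sqrt{1+1.4z}\geq(1-z)\frac{1+1.7z}{1+z},
$$
and the claim reduces to $6.1z^2-4.2z+0.8\geq0$, which is true.

On the plus side, $\varrho(t')/\varrho(\beta)\geq\min\{1,(1+0.7z)\sqrt{1-z}\}$. The inequality $\eta_+(1+X_+)\leq1$ is equivalent to $z(1-2z)^2+3z^4\geq0$. For the other one, note that $\big(\frac{1+0.7z}{1+0.5z}\big)^2\geq\frac{1+1.4z}{1+z}$. So it suffices to have $(1-z)(1+z+3z^2)^2\leq(1+z)(1+1.4z)$. The difference of the two sides is
$$
z\Big(\big(3z^2-\tfrac z2-\tfrac12\big)^2+3.75z^2-4.1z+1.15\Big)\geq0 .\qedhere
$$
\end{proof}

\subsection{The calibration}
Let $h(q)=(1+q)^{-3/2}$ and $\Delta(q,\xi)=\big(q^{-7/4}-\max\{\xi^{-1},q^{-1}\}\big)_+$. We set
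$$
M_\pm(\xi)=\int_0^1\Big(g^2h\,\eta_\pm(\xi)+gh\,\frac{\eta_\pm(q\xi)-\eta_\pm(\xi)}{1-q}+q^{5/2}\Delta\,\eta_\pm(\xi)\Big)dq .
$$

\begin{lemma}\label{numbers}
We have $M_\pm(\xi)\geq1.021\cdot0.403\,\Lambda(t)$ for all $\xi\in(0,1]$.
\end{lemma}
\begin{proof}
Let $I_0,\dots,I_3$ be the integrals over $(0,1)$ of $g^2h$, $gh$, $(1-q)gh$, and $(1+q)gh$. These integrands are products of nonnegative, decreasing, convex functions, so the midpoint rule bounds the integrals from below. The values, rounded down, are
$$
\begin{array}{c|ccccc}
q&0.1&0.3&0.5&0.7&0.9\\\hline
g&0.9135&0.8494&0.8107&0.7823&0.7597\\
h&0.8667&0.6746&0.5443&0.4511&0.3818
\end{array}
$$
They give $I_0>0.412$, $I_1>0.489$, $I_2>0.293$, and $I_3>0.685$. Furthermore,
$$
\int_0^1q^{5/2}\Delta\,dq=\tfrac27\xi-\tfrac4{35}\xi^{5/2}\geq\tfrac6{35}\xi .
$$
Consequently,
\begin{align*}
M_+&\geq I_0\eta_+(\xi)+\tfrac12I_1\xi+\tfrac12I_3\xi^2+\tfrac6{35}\xi(1-\xi)\geq0.412(1-\xi)+0.587\xi,\\
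M_-&\geq I_0(1-\xi)^2+2I_1\xi(1-\xi)+I_2\xi^2\geq0.412(1-\xi)+0.293\xi .
\end{align*}
Since $\Lambda$ is convex, it suffices to compare the endpoints. We have $1.021\cdot0.403<0.4115$, together with $0.4115\cdot\frac{0.587}{0.413}<0.585$ and $0.4115\cdot\frac{0.414}{0.586}<0.291$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hardy}]
Let $\beta=\beta_s$ and $\hat\varrho=\min\{\varrho,\varrho(\beta)\}$. On each side, $\hat\varrho$ is nonincreasing in $\xi$, and $\varrho/\hat\varrho\leq\varrho(\frac23)/\varrho(\beta)<1.021$.

Consider the pairs $x,y$ on the same side with $q=|x|^2/|y|^2<1-s$ and $q^{7/4}\xi<\xi'<q\xi$. They satisfy $\sgn(Q(y)-Q(x))=\mp1$. For these pairs we put
$$
\zeta(x,y)=-\zeta(y,x)=\mp(1-2\vartheta),\qquad\vartheta=4^{-s}\,\frac{\hat\varrho(t)}{\varrho(t)}\,\frac{\varrho(\beta)h(q)\eta_\pm(q\xi)}{(1-q)^2\varrho(t')A_s(q,t,t')} .
$$
For all other pairs, let $\zeta(x,y)=\sgn(Q(y)-Q(x))$. Then $\zeta$ is antisymmetric, and $|\zeta|\leq1$ by Lemma \ref{lower}. The function $\mathcal D(x)=\omega_7^{-1}\,p.v.\int\zeta(x,y)K(x-y)\,dy$ is homogeneous of degree $-2s$.

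Let $|x|=1$. Polar coordinates for $|y|>1$ and for $|y|<1$ show that $\pm(\mathcal D-H_{s,\beta})(x)$ equals
$$
4^{-s}\frac{\varrho(\beta)b_\pm}{\varrho(t)}\int_0^{1-s}\frac{h(q)}{q(1-q)^2}\bigg(q^s\hat\varrho(t)\eta_\pm(q\xi)(q-q^{7/4})\xi-q^{7/2}\int_{(\xi/q,\,\xi/q^{7/4})\cap(0,1)}\hat\varrho(t')\eta_\pm(q\xi')\,d\xi'\bigg)dq .
$$
By monotonicity, the inner integral is at most $\hat\varrho(t)\eta_\pm(\xi)\,\xi\,(q^{-7/4}-q^{-1}-\Delta)$. We replace $q^s$ by $1$, which is permitted since $\int_0^1\frac{1-q^s}{1-q}dq\to0$, and we use $h(q)\geq(1-q)^2$ in the term with $\Delta$. What remains is the bounded integrand of $M_\pm$. Hence, uniformly in $\xi$,
$$
\pm(\mathcal D-H_{s,\beta})(x)\geq\varrho(\beta)\,|t-\beta|\,\frac{\hat\varrho(t)}{\varrho(t)}\,(M_\pm(\xi)-o(1)).
$$
By Lemma \ref{numbers} and \eqref{driftbound}, there is $c>0$ such that $\sgn Q\cdot\mathcal D\geq c|Q||x|^{-2-2s}$ for all small $s$.

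Finally, $|1_E(y)-1_E(x)|\geq\zeta(x,y)(1_E(y)-1_E(x))$, with equality for $E=\cC$. We subtract the two relations, integrate against $\frac12K$ over $|x-y|>\eps$, and use the antisymmetry of $\zeta$. The truncated integrals defining $\mathcal D$ are $O(|x|^{-2s})$, so we may let $\eps\to0$. This gives
$$
P(E,B_R)-P(\cC,B_R)\geq\omega_7\int_{E\triangle\cC}\sgn Q\cdot\mathcal D\,dx,
$$
and \eqref{eq:hardy} follows.
\end{proof}

\section{Admissible minimizing sets}\label{sets}
Let $m_*$ be the value of $m$ on $\partial\cC$, and let $k_*(\tau),\tilde k_*(\tau)$ be the kernels at $m=m'=m_*$. Every admissible set has the form $E_\phi=\{m<m_*+\phi(\ell)\}$.

\begin{lemma}\label{cones}
\begin{enumerate}
\item Let $E$ be minimizing in $B_1$ and equal to $\cC_\beta$ outside $B_1$. If $\beta=\beta_s$, then $E=\cC$. If $\beta<\beta_s$, the origin is interior to $E$, and if $\beta>\beta_s$, it is interior to $E^c$.
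\item Let $E$ be admissible and minimizing in $\R^7$, with $\partial E\neq\emptyset$. Then every blow-down of $E$ is $\cC$. If $0\in\partial E$, then $E=\cC$.
\end{enumerate}
\end{lemma}
\begin{proof}
The case $\beta=\beta_s$ is Theorem \ref{hardy}. If $\beta<\beta_s$, then $E\supset\cC+h$ outside $B_1$ for all small $h\in\R^7$. By Lemma \ref{compare} this inclusion holds everywhere, so the origin is interior to $E$. The case $\beta>\beta_s$ is analogous. By (1), $\cC$ is the only admissible minimizing cone with nonempty boundary. Thus (2) follows from (F4).
\end{proof}

\subsection{The linearized operator}
Two spherical slices of an admissible set contribute $\frac12\omega_7^2(rr')^\gamma(\bar k(m+m')-2\Gamma)$ to $P$, where $m,m'$ are the measures of the slices. We expand this expression at $(m_*,m_*)$. Its linear part contributes a multiple of $\int\phi\,r^{2\gamma}d\ell$, with the coefficient $\int e^{\gamma\tau}(\bar k-2\partial_m\Gamma(m_*,m_*))\,d\tau$. This integral converges absolutely. Indeed, comparing $\cC\cap S^6$ with a tangent hemisphere shows that the bracket is $O(|\tau|^{-2s})$ near $\tau=0$.

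The remainder is given by \eqref{hessian}. For Lipschitz functions, $\cQ=O(|\tau|^{-2s})$ by Lemma \ref{kernel}. Since $\cC$ is minimizing, the coefficient above therefore vanishes. Hence, if $E_\phi$ is minimizing,
\begin{equation}\label{EL}
\int_0^1\iint(rr')^\gamma\cQ_\vartheta(\phi,\psi)\,d\ell\,d\ell'\,d\vartheta=0
\end{equation}
for all Lipschitz $\psi$ with compact support in an open interval where $\phi$ is small and Lipschitz. Here $\cQ_\vartheta$ is evaluated at $(m_*+\vartheta\phi,m_*+\vartheta\phi')$. The linearization of \eqref{EL} at $\phi=0$ is $\cL\phi=0$, where
$$
\cL\phi(\ell)=p.v.\int_\R e^{\gamma\tau}\big(\tilde k_*(\tau)\phi(\ell)-k_*(\tau)\phi(\ell+\tau)\big)\,d\tau .
$$
For $-2s<\operatorname{Re}z<7$ we have $\cL e^{-z\ell}=\sigma(z)e^{-z\ell}$, with the analytic symbol
$$
\sigma(z)=2\int_0^\infty\big(\tilde k_*\cosh(\gamma\tau)-k_*\cosh((\gamma-z)\tau)\big)\,d\tau .
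$$

\begin{lemma}\label{symbol}
For small $s$, there are $0<\gamma_0<\gamma<\gamma_1<7$ with $(1-s)\gamma_1>\gamma$ and the following properties. We have $\sigma(\gamma)>0$, and every continuous distributional solution of $\cL\phi=0$ with $|\phi|\leq\max\{1,e^{-\gamma_1\ell}\}$ is a multiple of $e^{-\gamma_0\ell}$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:hardy} to $E_\phi$ with $\phi=\eps e^{-\gamma\ell}f(\ell)$ and $f\in C_c^\infty(\R)$. Letting $\eps\to0$ gives
$$
\sigma(\gamma)\int f^2+\frac12\iint k_*(f-f')^2\geq c\int f^2,
$$
with $c$ independent of $s$. By dilating $f$ we obtain $\sigma(\gamma)\geq c$. By Lemma \ref{kernel}, $\sigma(\gamma+\delta)\geq c-C\delta^2$ for $|\delta|\leq1$, uniformly in $s$. So we may take $\gamma_1=\gamma+\delta$ with a fixed small $\delta$, and $\sigma(\gamma_1)>0$. On the real axis, $\sigma$ is strictly concave, and $\sigma(0)<0$. Thus it has exactly one zero $\gamma_0$ in $[0,\gamma_1]$. This zero is simple and lies in $(0,\gamma)$.

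We claim that there is no other zero with $0\leq\operatorname{Re}z\leq\gamma_1$. Write $\gamma-z=a+ib$ with $b\neq0$. Then
$$
\operatorname{Re}\sigma(z)=\sigma(\gamma-a)+2\int_0^\infty k_*\cosh(a\tau)(1-\cos b\tau)\,d\tau,\qquad\operatorname{Im}\sigma(z)=-2\int_0^\infty k_*\sinh(a\tau)\sin(b\tau)\,d\tau .
$$
The real part tends to infinity with $|b|$, and it is positive for $a\leq0$. For $0<a\leq\gamma$, it suffices to show that $k_*\sinh(a\tau)$ is strictly decreasing, since then the imaginary part does not vanish.

Let $q=e^{-2\tau}$ and $S(q)=(1-q)A_s(q,\beta_s,\beta_s)$. With $\lambda=\frac52+s$, the generating function of the Gegenbauer polynomials gives $S(q)=\sum_n\frac{n+\lambda}\lambda q^{n/2}\,\EE C_n^{(\lambda)}(Z)$. Each $C_n^{(\lambda)}$ is a nonnegative combination of the polynomials $C_j^{(5/2)}$ \cite[Section 7.1]{AAR}, and these are positive definite kernels on $S^6$. Hence all coefficients are nonnegative, and $S$ is nondecreasing. Now
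$$
2k_*\sinh(a\tau)=q^{s+(\gamma-a)/2}\,\frac{1-q^a}{1-q}\,S(q).
$$
If $a\geq1$, the fraction is nondecreasing in $q$. If $a<1$, the exponent exceeds $1$, and $q^{1-a}\frac{1-q^a}{1-q}=1-\frac{1-q^{1-a}}{1-q}$ is increasing. The claim follows.

Let $\phi$ be a solution. After mollification, all its derivatives satisfy the same growth bound up to constants. Split $\phi=\phi_1+\phi_2$ smoothly, with supports in $(0,\infty)$ and $(-\infty,1)$. The function $f=\cL\phi_1=-\cL\phi_2$ and its derivatives are $O(e^{2s\ell})$ at $-\infty$ and $O(e^{-7\ell})$ at $+\infty$. Thus $\hat f(z)=\int fe^{z\ell}d\ell$ is analytic and rapidly decreasing in $-2s<\operatorname{Re}z<7$. For small $\eps>0$, we have $\hat\phi_1=\hat f/\sigma$ on $\operatorname{Re}z=-\eps$ and $\hat\phi_2=-\hat f/\sigma$ on $\operatorname{Re}z=\gamma_1+\eps$. By inversion and the residue theorem, $\phi$ is a multiple of $e^{-\gamma_0\ell}$.
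\end{proof}

From now on $s$ is fixed and small, and constants may depend on $s$.

\subsection{The rate of convergence to the cone}
\begin{prop}\label{leaves}
Let $E=E_\phi\neq\cC$ be minimizing in $\R^7$, with $\partial E\neq\emptyset$. Then $E\supset\cC$ or $E\subset\cC$, and $\int_\R r^{2\gamma}\phi^2\,d\ell=\infty$.
\end{prop}
\begin{proof}
By Lemma \ref{cones} and (F4), $\phi$ is $C^1$ for large $\ell$ and tends to zero together with its derivative.

\textbf{Step 1.} We show that $|\phi|e^{\gamma_1\ell}$ is unbounded. Suppose not, and let $F=E\triangle\cC$, $R=e^T$, and $h=e^{-\gamma_1T}$. By \eqref{exchange} with $A=B_R$ and by \eqref{eq:hardy},
$$
c_0\int_{F\cap B_R}\frac{|Q|}{|x|^{2+2s}}\,dx\leq2\iint_{(F\cap B_R)\times(F\setminus B_R)}K .
$$
Pairs with $\tau\geq1$ contribute at most $CR^{2\gamma}h^2$. By Lemma \ref{kernel}, the other pairs contribute at most
$$
CR^{2\gamma}\int_0^1\min\{h^2\tau^{-2-2s},h\tau^{-1-2s}\}\,\tau\,d\tau\leq CR^{2\gamma}h^{2-2s}.
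$$
This tends to zero as $T\to\infty$, because $(1-s)\gamma_1>\gamma$. Hence $E=\cC$, a contradiction.

\textbf{Step 2.} For large $T$, the function $|\phi(\ell)|e^{\gamma_1\min\{\ell,T\}}$ therefore attains its maximum at a point $\ell_T$, and $\ell_T\to\infty$. With $d_T=\ell_T-T$, the function $\phi_T=\phi(\ell_T+\cdot)/\phi(\ell_T)$ satisfies
\begin{equation}\label{growth}
|\phi_T(\ell)|\leq e^{\gamma_1(\min\{d_T,0\}-\min\{d_T+\ell,0\})}\leq\max\{1,e^{-\gamma_1\ell}\}.
\end{equation}
We test the translated equation \eqref{EL} with $\chi^2\phi_T$, where $\chi\in C_c^\infty(\R)$, and use
$$
(f-f')(\chi^2f-\chi'^2f')=(\chi f-\chi'f')^2-ff'(\chi-\chi')^2\qquad\text{for }f=\phi_T/J .
$$
For small $|\tau|$, the kernel $\tilde k$ is comparable to $|\tau|^{-2-2s}$, and $J$ is uniformly Lipschitz in $\ell$. The remaining terms are bounded by Lemma \ref{kernel} and \eqref{growth}. Hence $\phi_T$ is bounded in $H^{\frac12+s}_{loc}(\R)\subset C^s_{loc}(\R)$, and subsequences converge locally uniformly.

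For a fixed smooth test function, the region $|\tau|<\delta$ contributes $O(\delta^{\frac12-s})$ to the equation, by the Cauchy--Schwarz inequality. Elsewhere we use dominated convergence. Every limit thus solves $\cL\phi=0$, and it equals $e^{-\gamma_0\ell}$ by Lemma \ref{symbol}. Since $0<\gamma_0<\gamma_1$, the first bound in \eqref{growth} near $\ell=0$ forces $d_T\to0$. Consequently,
$$
\phi(T+\ell)/\phi(T)\to e^{-\gamma_0\ell}\qquad\text{locally uniformly as }T\to\infty .
$$
So $\phi$ has a fixed strict sign for large $\ell$, and Lemma \ref{compare} gives the inclusion. The integral diverges because $\gamma_0<\gamma$.
\end{proof}

\section{The Dirichlet problem in large balls}\label{dirichlet}
Let $\mathcal M(R,\beta)$ be the set of minimizers in $B_R$ with the exterior data $\sgn Q_\beta$.

\subsection{Symmetry and a density estimate}
\begin{lemma}\label{symmetry}
Every $u\in\mathcal M(R,\beta)$ is admissible.
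\end{lemma}
\begin{proof}
For $O\in G$, the minimizers $u$ and $u\circ O$ are ordered by Lemma \ref{compare}. They have the same integral over $B_R$, so they coincide.

Let $O_\delta$ be the rotation of the $(x_1,x_5)$-plane by a small angle $\delta>0$, and let $w=u\circ O_{-\delta}-u\circ O_\delta$. Then $w$ is odd in $x_1$ and in $x_5$. Moreover, $t\circ O_{-\delta}-t\circ O_\delta=2x_1x_5|x|^{-2}\sin2\delta$. Hence $x_1x_5w\geq0$ outside $B_R$, where this function does not vanish identically. Apply \eqref{exchange} with $A=\{x_1x_5w<0\}$ and fold the integral onto the quadrant $\{x_1,x_5>0\}$. The folded kernel is positive, since $K$ is a mixture of Gaussians. Thus the integral is negative unless $|A|=0$. Therefore $|A|=0$, and $u$ is nondecreasing in $t$.
\end{proof}

The next lemma is a version of the density estimates of \cite{SV14} which holds up to the boundary. It applies to $-u$ as well.

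\begin{lemma}\label{density}
There are $\eps_0,r_0>0$ with the following property. Let $u$ be a minimizer in $B_R$ and $r\geq r_0$. If $u=1$ in $B_r(x_0)\setminus B_R$ and $\fint_{B_r(x_0)}(1-u)\leq\eps_0$, then $u(x_0)>\frac34$.
\end{lemma}
\begin{proof}
Let $V(\rho)=|\{u<\frac78\}\cap B_\rho(x_0)|$. For $\rho\leq r$ and a large constant $L$, put
$$
d=(\rho-|x-x_0|)_+,\qquad f=1-2\min\{1,(L/d)^s\},\qquad z=(f-u)_+ .
$$
Then $z=0$ where $d\leq L$, and $|(-\Delta)^sf|\leq Cd^{-2s}$ elsewhere, with $C$ independent of $L$. Comparing $u$ with $\max\{u,f\}=u+z$ gives
$$
\frac{C_{7,s}}4\iint(z-z')^2K\leq\int_{\{z>0\}}\big(z(-\Delta)^sf+W(f)-W(u)\big)\,dx .
$$
Where $u\geq\frac78$ and $z>0$, we have $W(u)-W(f)\geq(1-f)z\geq2L^{2s}d^{-2s}z$. We fix $L$ so that the integrand is nonpositive there. Elsewhere it is at most $Cd^{-2s}$.

For large $\rho$, we have $z\geq\frac1{16}$ on $\{u<\frac78\}\cap B_{\rho/2}(x_0)$. We apply the Sobolev inequality and average over the radius. This gives
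$$
V(\rho)^{1-2s/7}\leq C\rho^{-2s}V(4\rho)\qquad\text{for }\rho_0\leq\rho\leq r/4,
$$
with a constant $\rho_0\geq1$. If $\eps_0$ is small, iteration yields $V(\rho)\leq C\eps_0\rho^7$ down to the scale $\rho_0$. In particular, $V(1)\leq C\eps_0$.

Comparing $u$ with $\min\{u+\psi,1\}$ for $\psi\geq0$ shows that $(-\Delta)^su\geq-1$ weakly in $B_r(x_0)$. Thus $u(x_0)\geq\int u\,\mathcal P_\delta-C\delta^{2s}$, where $\mathcal P_\delta$ is the Poisson kernel of $B_\delta(x_0)$ at its center. Choosing first $\delta$ and then $\eps_0$ small gives the claim.
\end{proof}

\subsection{Two minimizers with the same data}
We now show that the difference of two minimizers has a finite weighted norm, in contrast to Proposition \ref{leaves}. The proof interpolates level sets, an idea going back to \cite{AB98} for nonlocal transition layers. For a $G$-invariant function $w$ with spherical means $\bar w$, let $\cN(w)=\int_\R r^{2\gamma}\bar w^2\,d\ell$.

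\begin{prop}\label{gap}
There are $\eps_1,C>0$ with the following property. Let $|\beta-\beta_s|\leq\eps_1$ and $r_1\geq1/\eps_1$. If $u^-\leq u^+$ belong to $\mathcal M(R,\beta)$ and
\begin{equation}\label{close}
\fint_{B_r}|u^\pm-\sgn Q|\,dx\leq\eps_1\qquad\text{for all }r\geq r_1,
\end{equation}
then $\cN(u^+-u^-)\leq Cr_1^{2\gamma}$.
\end{prop}
\begin{proof}
Let $w=u^+-u^-$ and $\sigma=\sigma(\gamma)>0$. Note that $\cN=\cN(w)$ is finite, since $w$ has compact support.

\textbf{Step 1: Choice of constants.} Let $h(\tau)$ be the supremum of $k-\tilde k$ over $m,m'\in[\frac14,\frac34]$. It is integrable by Lemma \ref{kernel}. Choose $\delta>0$ such that $D=\{\delta\leq|\tau|\leq1/\delta\}$ satisfies
$$
\int_D(e^{\gamma\tau}\tilde k_*-k_*)\,d\tau\geq\tfrac34\sigma\qquad\text{and}\qquad\int_{D^c}h\,d\tau\leq\tfrac18\sigma .
$$
The function $Y=e^{\gamma\tau}\frac{J'}J\tilde k-k$ is continuous on the compact set $D\times[\frac14,\frac34]\times[0,1]$. Choose $a\in(0,\frac1{10})$ such that, for $\tau\in D$ and $|m-m_*|,|m'-m_*|\leq a$, it differs from $e^{\gamma\tau}\tilde k_*-k_*$ by at most $\sigma/(8|D|)$. The number $\eps_1$ is chosen last, and the constants below do not depend on it.

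\textbf{Step 2: Away from the cone.} By \eqref{close} and Lemma \ref{density}, we have $u^\pm\sgn Q>\frac34$ where $r>r_1$ and $|m-m_*|\geq a/8$, provided that $\eps_1$ is small. In $B_R$ we have $(-\Delta)^sw+\mathcal Vw=0$ with $\mathcal V=(u^+)^2+u^+u^-+(u^-)^2-1$, and $\mathcal V\geq\frac{11}{16}$ in that region.

Let $\eta=\eta_0(m)1_{\{r>r_1\}}$, where $\eta_0$ is Lipschitz, vanishes for $|m-m_*|\leq a/8$, and equals $1$ for $|m-m_*|\geq a/4$. Testing with $w\eta^2$ gives
$$
\int w^2\eta^2\,dx\leq C\iint ww'(\eta-\eta')^2K\leq C(r_1^{2\gamma}+\cN).
$$
Here the pairs with exactly one point in $B_{r_1}$ give the first term. For the pairs outside $B_{r_1}$, we used that $\sup_{m,m'}(\eta_0-\eta_0')^2k$ is integrable in $\tau$ by Lemma \ref{kernel}. Therefore
\begin{equation}\label{bulk}
\cB:=\iint_{r>r_1,\ |m-m_*|\geq a/4}r^{2\gamma}w^2\,dm\,d\ell\leq Cr_1^{-2s}(r_1^{2\gamma}+\cN).
\end{equation}

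\textbf{Step 3: Localization.} Let $\Omega_b=\{r>r_1,\ m<b\}$ and $\cI(b)=\iint_{\Omega_b\times\Omega_b^c}ww'K$. We average $\cI(b)$ over $b\in[m_*-a,m_*-\frac a2]$, and separately over $b\in[m_*+\frac a2,m_*+a]$. Pairs with a point in $B_{r_1}$ contribute $Cr_1^{2\gamma}$. For the other pairs, averaging produces a factor which is at most $C|m-m'|$, and which vanishes unless the interval between $m$ and $m'$ meets the range of $b$.

By Lemma \ref{kernel}, the resulting kernel is integrable in $(\tau,m')$ uniformly in $m$, and vice versa. So the pairs with both points in the region of \eqref{bulk} contribute $C\cB$. For the remaining pairs, one point is in that region and $|m-m'|\geq a/4$. Then $k\leq Ce^{-|\tau|}$, and they contribute $C\sqrt{\cB\cN}$. Hence there are $b_0,b_1$ in the two intervals with
\begin{equation}\label{I}
\cI(b_0)+\cI(b_1)\leq C\big(r_1^{2\gamma}+\cB+\sqrt{\cB\cN}\big).
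\end{equation}
The functions $v_i=u^-+w1_{\Omega_{b_i}}$ are admissible and have the same exterior data as $u^\pm$. By \eqref{exchange},
\begin{equation}\label{almost}
\cE(v_i,B_R)\leq\cE(u^-,B_R)+C\cI(b_i),\qquad i=0,1 .
\end{equation}

\textbf{Step 4: Convexity.} For $\lambda\in(-1,1)$, let $\mu_i(\lambda,\ell)$ be the normalized measure of $\{v_i>\lambda\}\cap\partial B_r$, and let $\psi=\mu_1-\mu_0\geq0$. Where $\psi>0$, we have $r>r_1$ and $\mu_0,\mu_1\in[b_0,b_1]$. For $\vartheta\in[0,1]$, let $v_\vartheta$ be the admissible function whose superlevel sets have the measures $\mu_\vartheta=\mu_0+\vartheta\psi$.

The spherical mean of any function of $v_\vartheta$ is affine in $\vartheta$. Moreover,
$$
\iint(v_\vartheta+1)(v'_\vartheta+1)\,k\,dm\,dm'=\iint\Gamma\big(\mu_\vartheta(\lambda,\ell),\mu_\vartheta(\lambda',\ell')\big)\,d\lambda\,d\lambda' .
$$
We apply Taylor's formula for each pair of different radii and then integrate. With the energies taken in $B_R$, this gives
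$$
\cE(v_0)+\cE(v_1)-2\cE(v_{1/2})=\frac{C_{7,s}\omega_7^2}2\int_0^1\min\{\vartheta,1-\vartheta\}\int(rr')^\gamma\cQ(\psi,\psi)\,d\lambda\,d\lambda'd\ell\,d\ell'\,d\vartheta,
$$
where $\cQ$ is evaluated at $(\mu_\vartheta,\mu'_\vartheta)$. Let $\Psi=r^\gamma\psi$. By \eqref{hessian} and $2\Psi\Psi'\leq\Psi^2+\Psi'^2$,
$$
(rr')^\gamma\cQ(\psi,\psi)\geq\begin{cases}-h(\tau)(\Psi^2+\Psi'^2)&\text{for }\tau\notin D,\\ Y(\tau,\mu_\vartheta,\mu'_\vartheta)\Psi^2+Y(-\tau,\mu'_\vartheta,\mu_\vartheta)\Psi'^2&\text{for }\tau\in D.\end{cases}
$$
In particular, the integrals above are well defined.

Fix $(\lambda,\ell)$ with $\Psi>0$. Since $u^-\leq v_\vartheta\leq u^+$, assumption \eqref{close} gives $\int_D\int_{-1}^1|\mu'_\vartheta-m_*|\,d\lambda'd\tau\leq C\eps_1$. So the set where $|\mu'_\vartheta-m_*|>a$ has measure at most $C\eps_1$. By Step 1, for small $\eps_1$,
$$
\int_{-1}^1\Big(\int_DY\,d\tau-\int_{D^c}h\,d\tau\Big)d\lambda'\geq\sigma-C\eps_1\geq\frac\sigma2 .
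$$
Since $\cE(v_{1/2})\geq\cE(u^-)$, it follows from \eqref{almost} that
$$
\iint\Psi^2\,d\lambda\,d\ell\leq C(\cI(b_0)+\cI(b_1)).
$$

\textbf{Step 5: Conclusion.} For $r>r_1$ we have $\bar w=\int\psi\,d\lambda+\int_{m\notin[b_0,b_1]}w\,dm$. By Step 4 and \eqref{I},
$$
\cN\leq C\big(r_1^{2\gamma}+\cB+\sqrt{\cB\cN}\big).
$$
In view of \eqref{bulk}, the terms containing $\cN$ can be absorbed when $r_1$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{seven}]
\textbf{Step 1.} Fix a small $\delta>0$. By (F3) and Lemmas \ref{cones} and \ref{density}, for large $R$ all minimizers with $\beta=\beta_s-\delta$ are positive at the origin, and those with $\beta=\beta_s+\delta$ are negative there. Consider the set of $\beta$ admitting a minimizer with $u(0)\geq0$, and the set of $\beta$ admitting one with $u(0)\leq0$. Both are closed by (F1), and they cover $[\beta_s-\delta,\beta_s+\delta]$. So they intersect in this interval. Using Lemma \ref{compare}, we obtain $R_n\to\infty$, $\beta_n\to\beta_s$, and $u_n^\pm\in\mathcal M(R_n,\beta_n)$ with
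$$
u_n^-\leq u_n^+\qquad\text{and}\qquad u_n^-(0)\leq0\leq u_n^+(0).
$$
By (F3) and Lemma \ref{cones}, $u_n^\pm(R_n\cdot)\to\sgn Q$ in $L^1_{loc}$. Hence the distances $d_n^\pm$ from the origin to $\{|u_n^\pm|\leq\frac34\}$ are $o(R_n)$.

\textbf{Step 2.} We claim that one of the sequences $d_n^\pm$ has a bounded subsequence. Suppose that both tend to infinity, and let $d_n=\max\{d_n^+,d_n^-\}$. We may assume $d_n=d_n^+$, the other case being analogous.

Let $r_n/d_n\to\infty$. If $R_n/r_n$ is bounded, then $u_n^\pm(r_n\cdot)\to\sgn Q$ by Step 1. If $R_n/r_n\to\infty$, every limit is given by an admissible minimizing set. Its boundary contains the origin by Lemma \ref{density}, so it is $\cC$ by Lemma \ref{cones}. Therefore there is $M$ such that \eqref{close} holds with $r_1=Md_n$ for all large $n$.

Along a subsequence, $u_n^\pm(d_n\cdot)$ converge to $1_{E^\pm}-1_{(E^\pm)^c}$, where $E^\pm$ are admissible and minimizing. Proposition \ref{gap}, scaling, and Fatou's lemma give
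\begin{equation}\label{finite}
\cN(1_{E^+}-1_{E^-})\leq CM^{2\gamma}.
\end{equation}
By Lemma \ref{density}, both sets have nonempty boundary, and the origin is not interior to $E^-$. If $0\in\partial E^-$, then $E^-=\cC$. Otherwise $E^-$ omits a ball around the origin, and Proposition \ref{leaves} gives $E^-\subset\cC$. On the other hand, $B_1\subset E^+$. So Proposition \ref{leaves} gives $E^+\supset\cC$ and $\cN(1_{E^+}-1_\cC)=\infty$. This contradicts \eqref{finite}.

\textbf{Step 3.} By Step 2 and (F1), a subsequence of $u_n^+$ or of $u_n^-$ converges to an admissible minimizer $v$ in $\R^7$ with $|v|\leq\frac34$ at some point. Then $|v|<1$ by (F1). By (F3) and Lemmas \ref{density} and \ref{cones}, every blow-down of $v$ is $\sgn Q$.
\end{proof}

\section{Monotone solutions in dimension eight}\label{eight}
We write points of $\R^8$ as $(x,x_8)$, and \textit{monotone} means nondecreasing in $x_8$. Let $v$ be given by Theorem \ref{seven}, and normalize the layer in (F2) by $\Phi(0)=v(0)$. For $R>0$ and $\alpha\in(0,1]$, put
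$$
\Sigma_R=B_R\times\R,\qquad g_\alpha(x,x_8)=\Phi\big((1-\alpha)\Phi^{-1}(v(x))+\alpha x_8\big).
$$
We use the following observation. If $u$ is a monotone minimizer in $\Sigma_R$, then its limits $u(\cdot,\pm\infty)$ are minimizers in $B_R\subset\R^7$. Indeed, by (F1) they are minimizers in $\Sigma_R$ which do not depend on $x_8$. A better competitor in $\R^7$, inserted for $|x_8|<L$, would lower the energy by $cL+o(L)$.

\begin{lemma}\label{cylinder}
There is a unique monotone minimizer $u_\alpha$ in $\Sigma_R$ with the exterior data $g_\alpha$. It is $G$-invariant, and in $\Sigma_R$ it is strictly increasing in $x_8$ from $-1$ to $1$. The map $\alpha\mapsto u_\alpha$ is continuous in $C^1_{loc}(\Sigma_R)$.
\end{lemma}
\begin{proof}
Minimize in $B_R\times(-L,L)$, with the data $g_\alpha$ outside $\Sigma_R$ and $\sgn x_8$ in the rest of $\Sigma_R$. Lemma \ref{compare}, applied to a minimizer and its translates, shows that it is monotone. Letting $L\to\infty$ gives existence. By the observation above, every monotone minimizer with the data $g_\alpha$ has the limits $\pm1$. Strict monotonicity follows from (F1).

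Let $u,\tilde u$ be two such minimizers, $h>0$, and $w=\tilde u(x,x_8+h)-u(x,x_8)$. Then $w>0$ outside $\Sigma_R$. Identity \eqref{exchange} with $A=\{w<0,\ |x_8|<L\}$ gives
$$
\iint_{A\times\{w>0\}}|w||w'|K\leq\iint_{A\times(\Sigma_R\cap\{|y_8|\geq L\})}|w||w'|K .
$$
The kernel is integrable over the product of two complementary half-cylinders, and $w\to0$ at both ends of $\Sigma_R$. So the right-hand side tends to zero as $L\to\infty$, and $w\geq0$. Letting $h\to0$ and exchanging the roles of $u$ and $\tilde u$ gives uniqueness. Invariance and continuity follow from uniqueness and (F1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $R$ and define $h_\alpha$ by $u_\alpha(0,h_\alpha)=v(0)$. By Lemma \ref{cylinder}, the function $\Theta(\alpha)=\partial_{x_8}u_\alpha(0,h_\alpha)$ is continuous on $(0,1]$. By (F2), $u_1=\Phi(x_8)$, so $\Theta(1)=\Phi'(0)$.

We claim that $\Theta(\alpha)\to0$ as $\alpha\to0$. Along a subsequence, $\alpha h_\alpha\to b\in[-\infty,\infty]$. The translates $u_\alpha(x,x_8+h_\alpha)$ then converge to a monotone minimizer $u_0$ in $\Sigma_R$, with the data $\Phi(\Phi^{-1}(v)+b)$ and with $u_0(0,0)=v(0)$. If $b>0$, Lemma \ref{compare} and (F1) give $u_0(0,-\infty)>v(0)$, which is impossible. The case $b<0$ is excluded in the same way. So $b=0$.

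Now $v$ is the only minimizer in $B_R$ with its own data. Indeed, any other one also minimizes in $B_{2R}$, hence is ordered with $v$, and it touches $v$ in $B_{2R}\setminus B_R$. Thus $u_0(\cdot,\pm\infty)=v$. Consequently $u_0=v$, and the claim follows.

For each $R$, we can therefore choose $\alpha$ with $\Theta(\alpha)=\frac12\Phi'(0)$. We translate $u_\alpha$ by $h_\alpha$ and let $R\to\infty$ along a subsequence. The limit is a monotone, $G$-invariant minimizer $u$ in $\R^8$ with
$$
u(0)=\Phi(0)\qquad\text{and}\qquad\nabla u(0)=\tfrac12\Phi'(0)\,e_8 .
$$
The strong maximum principle gives $|u|<1$ and $\partial_{x_8}u>0$.

Suppose that $u$ is one-dimensional. Then it is an increasing function of $x_8$ alone. Its limits are constant minimizers, and hence equal to $\pm1$; the zero function is not a minimizer, because its energy in $B_R$ grows like the volume. By (F2), $u=\Phi(x_8)$. This contradicts $\partial_{x_8}u(0)=\frac12\Phi'(0)$, and the theorem is proved.
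\end{proof}

\end{document}
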